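\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[english]{babel}
\usepackage{hyperref}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\homeo}{\mathrm{Homeo}}
\newcommand{\diff}{\mathrm{Diff}}
\newcommand{\cont}{\mathrm{Cont}}
\newcommand{\tb}{\mathrm{tb}}
\DeclareMathOperator{\inte}{int}

\newtheorem*{ques*}{Question}
\newtheorem*{theo*}{Theorem}
\newtheorem{corointro}{Corollary}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}

\title{On closed subgroups of the group of homeomorphisms of a contact three-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Let $(M,\xi)$ be a closed connected contact $3$-manifold. We prove that the elements of $\homeo_0(M)$ which are uniform limits of contactomorphisms form a maximal closed subgroup of $\homeo_0(M)$. The conjugacy class of this subgroup determines $\xi$ up to diffeomorphism.
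\end{abstract}

\section{Introduction}

A closed group of homeomorphisms acting transitively on a manifold can be thought of as a geometry that makes sense without derivatives. On the circle, Ghys proposed a list of such groups (\cite{Ghys}), and Giblin and Markovic proved that it contains all those with a nontrivial path component (\cite{GM}). In higher dimension no list is in sight (see \cite{KT} for the two-sphere), and a first task is to find the maximal closed subgroups of $\homeo_0(M)$, the identity component of the group of homeomorphisms. Le Roux proved that the volume preserving elements form one (\cite{LR}).

Let us recall the smooth situation. There are three classical geometries with infinite dimensional automorphism groups, given by a volume form, a symplectic form or a contact structure. Gromov proved maximality theorems for the last two (\cite[\S 3.4.4]{Gromov}, see also \cite{MS}). In the contact case, the contact isotopies together with any non-contact \emph{diffeomorphism} generate a group whose closure contains $\diff_0(M)$. This is the source of Gromov's alternative, and of the theorem that a diffeomorphism which is a uniform limit of contactomorphisms is a contactomorphism (\cite{MS}). The homeomorphisms which are uniform limits of contactomorphisms are called \emph{contact homeomorphisms}. They are known to retain many rigidity properties (see for instance \cite{Usher,DRS,Stokic,SS}). M\"uller showed that one such property, the preservation of Eliashberg's shape invariant, characterizes the contact maps among smooth maps (\cite{Muller}). Comparing the theorems of Gromov and Le Roux leads to the following question.

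\begin{ques*}
Is the group of contact homeomorphisms maximal among closed subgroups? Or is there a coarser topological geometry, which remembers only a part of contact rigidity?
\end{ques*}

We answer it in dimension three. Let $M$ be a closed connected $3$-manifold with a contact structure $\xi$, tight or overtwisted. All our contact structures are cooriented, but contactomorphisms are not required to preserve the coorientation. Groups of homeomorphisms carry the uniform topology. We write $\homeo(M,\xi)$ for the group of contact homeomorphisms, and $\homeo_0(M,\xi)$ for its intersection with $\homeo_0(M)$. For any contact manifold $Y$, we write $\cont_0(Y)$ for the group of time-one maps of compactly supported contact isotopies.

\begin{theo*}
Let $G$ be a closed subgroup of $\homeo(M)$ which contains $\cont_0(M)$. Then either $G\subset\homeo(M,\xi)$ or $G\supset\homeo_0(M)$. In particular, $\homeo_0(M,\xi)$ is a maximal closed subgroup of $\homeo_0(M)$.
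\end{theo*}

No regularity is required of the elements of $G$. Thus any contact invariant whose stabilizer is closed and does not contain $\homeo_0(M)$ gives a sufficient condition for approximation by contactomorphisms. Here is an example; cores of solid tori are defined in the next section.

\begin{corointro}\label{coro.knot}
Let $L$ be a null-homologous Legendrian knot in $M$, and let $\cV$ be the family of open solid tori having a core which is Legendrian isotopic to $L$. Every homeomorphism $f$ of $M$ with $f(\cV)=\cV$ is a contact homeomorphism.
\end{corointro}

By the Oxtoby--Ulam theorem, the maximal subgroups of \cite{LR} form a single conjugacy class. The contact ones behave differently.

\begin{corointro}\label{coro.conj}
A homeomorphism $M\to M'$ which conjugates $\homeo_0(M,\xi)$ to $\homeo_0(M',\xi')$ is a uniform limit of contactomorphisms. Consequently, for every closed connected orientable $3$-manifold $M$, the group $\homeo_0(M)$ has infinitely many conjugacy classes of transitive maximal closed subgroups.
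\end{corointro}

Gromov's argument starts from the derivative of the non-contact element, which we do not have. As in \cite{LR}, we shall instead isolate a quantity that $G$ either preserves or modifies at will. The role of the mass of a ball is played by the maximal Thurston--Bennequin invariant $\tau(V)$ of the cores of a solid torus $V$. This is a relative of the shape of \cite{E91} and of the width of \cite{EH}; in \cite{DRS}, Thurston--Bennequin bounds are used to prove a non-squeezing property of Legendrian knots. In section~\ref{sec.flex} we show that if $G$ violates this non-squeezing once, then it contains $\homeo_0(M)$. In section~\ref{sec.rigid} we show that otherwise the elements of $G$ preserve $\tau$ on small solid tori. In section~\ref{sec.approx} we show that any homeomorphism with this last property is a limit of contactomorphisms.

\section{Solid tori}

In this section we fix the vocabulary and state the known results that we use. All manifolds are of dimension three unless otherwise specified, and contact manifolds are oriented by their contact structure.

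\paragraph{Topology} Every homeomorphism between smooth $3$-manifolds is a limit of diffeomorphisms (\cite{Moise,Munkres}). An open embedding which is close enough to the inclusion agrees, near a given compact set, with the end of a small ambient isotopy (\cite{EK}). Together with Cerf's theorem (\cite{Cerf}), this shows that $\diff_0(M)$ is dense in $\homeo_0(M)$.

An \emph{open solid torus} is a manifold $V$ homeomorphic to $\bbS^1\times\bbR^2$, and a \emph{core} of $V$ is the image of $\bbS^1\times\{0\}$ under some homeomorphism. Any two cores are ambient isotopic, smoothly so if they are smooth. A solid torus $V'\subset V$, open or compact, is \emph{concentric} if its cores are cores of $V$. This holds as soon as the interior of $V'$ contains a core of $V$, because a torus separating the two ends of $\bbT^2\times\bbR$ is incompressible, hence isotopic to $\bbT^2\times\{0\}$ (\cite{Wald}).

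A \emph{framing} of $V$ is a framing of its core, and concentric solid tori have the same framings. When $V$ is oriented, two framings differ by an integer, so that framings are ordered. A homeomorphism $f$ induces a map $f_*$ on framings. It preserves the differences if $f$ preserves the orientation, and changes their sign otherwise. In $\bbR^3$ or $\bbS^3$ we identify framings with integers, the Seifert framing being $0$.

\paragraph{The invariant $\tau$} We denote by $\tb(L)$ the contact framing of a Legendrian knot $L$. For an open solid torus $V$ in a contact manifold we set
$$
\tau(V)=\sup\{\tb(L) : L \text{ is a Legendrian core of } V\}.
$$
We use two cases of the Bennequin inequality (\cite{Benn,E92}). In a tight manifold, a Legendrian unknot has $\tb\leq -1$; and if two Legendrian knots $L,L'$ cobound an annulus which induces the framing $\lambda$, then
\begin{equation}\label{eq.benn}
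(\tb(L)-\lambda)+(\tb(L')-\lambda)\leq 0.
\end{equation}
A \emph{standard unknot} is a Legendrian unknot in a Darboux ball with $\tb=-1$. Every Legendrian arc has arbitrarily small meridians which are standard unknots: choose coordinates in which the front of the arc is a point, and surround it with the usual front with two cusps.

We say that a homeomorphism $f$ between contact manifolds \emph{preserves $\tau$ locally} if it preserves the orientation, and if every point has a neighbourhood in which all open solid tori $V$ satisfy $\tau(f(V))=f_*\tau(V)$. A contact homeomorphism $f=\lim\phi_k$ satisfies this equality for all $V$. Indeed, if $L$ is a Legendrian core of $V$, then for large $k$ the knot $\phi_k(L)$ is a Legendrian core of $f(V)$ with contact framing $f_*\tb(L)$, and the same applies to $f^{-1}$.

\paragraph{Tubes} Let $J=(\bbR/2\pi\bbZ)\times\bbR^2$ with the contact form $dz-y\,dx$, and let $L_0=\{y=z=0\}$. A \emph{tube} is a contact manifold $N$ isomorphic to $J$, and an \emph{axis} of $N$ is the image of $L_0$ under some isomorphism. Every Legendrian knot is an axis of arbitrarily thin tubes, and finite covers of tubes are tubes. The complement of a standard unknot in the standard sphere $\bbS^3$ is a tube (\cite{DG}). Every Legendrian core of a tube $N$ is Legendrian isotopic to a stabilization $S_+^aS_-^b(L)$ of a given axis $L$, with $a,b\geq0$ (\cite{DG}, see also \cite{CDL}). In particular $\tau(N)=\tb(L)$, and every Legendrian core with this framing is an axis.

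Cutting off the Hamiltonian of the contact vector field $-y\partial_y-z\partial_z$, near $L_0$ and near infinity, gives the following contraction property.
\begin{itemize}
\item[(A)] Every neighbourhood $U$ of an axis of a tube $N$ contains a compact concentric solid torus $U'$, such that every compact subset of $N$ is sent into $U$ by some element of $\cont_0(N\setminus U')$.
\end{itemize}
Note that a smooth isotopy carries a standard unknot into a tube around its stabilization. Its time-one map does not preserve $\tau$, and so $\homeo_0(M,\xi)\neq\homeo_0(M)$.

\paragraph{Convex surfaces} A surface is \emph{convex} if it is transverse to a contact vector field. Its \emph{dividing set} is the curve along which this field is tangent to $\xi$. Near a standard unknot $m$ we fix coordinates $(\theta,x,y)\in(\bbR/2\pi\bbZ)\times\bbR^2$ in which $m=\{x=y=0\}$ and $\xi=\ker(\cos\theta\,dx-\sin\theta\,dy)$; the product framing is then the Seifert framing. A compact surface bounded by standard unknots is \emph{collared} if near each of them it is the product of the circle with a ray of the $(x,y)$-plane. Surfaces which meet only along $m$ and induce the Seifert framing can be made collared by a $C^0$-small isotopy. The following facts are due to Giroux, and to Kanda and Honda for surfaces with boundary (\cite{G91,Kanda}, \cite[\S3]{Honda}), except for the last sentence of (C3), which is due to Eliashberg (\cite{E92}).
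\begin{itemize}
\item[(C1)] A closed or collared orientable surface becomes convex after a $C^\infty$-small perturbation away from its boundary. The dividing set meets each boundary circle in two antipodal points, determined by the ray. When two collared convex surfaces meet along $m$, the corner can be rounded by smoothing the union of the two rays. The result is convex, and the dividing sets are joined by a rule which depends only on the rays.
\item[(C2)] Let $S$ be collared and convex. Disjoint closed curves in $S$, each of which meets the dividing set transversally in two points, can be made Legendrian, with twisting $-1$ relative to $S$, by an isotopy of $S$. Suppose that $S$ is also convex for a contact structure $\eta$ equal to $\xi$ near $\partial S$, and that the two dividing sets are isotopic relative to $\partial S$. Then an isotopy makes $\eta$ equal to $\xi$ near $S$. Both isotopies may be supported arbitrarily close to some compact subset of $S\setminus\partial S$.
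\item[(C3)] In a tight manifold the dividing set of a convex sphere is connected, and on any other convex surface no closed dividing curve bounds a disc. Two tight structures on a ball which agree near the boundary are isotopic relative to a neighbourhood of the boundary.
\end{itemize}

\paragraph{Slopes} A \emph{convex solid torus} is a compact smooth solid torus $W$ with convex boundary in a tight manifold. If its dividing curves are homologous to $q\lambda+p\mu$, where $\lambda$ is a framing and $\mu$ is the meridian, then $q\neq0$, and the \emph{slope} of $W$ is the rational framing $s(W)=\lambda+p/q$. We need three consequences of the classification of tight structures on solid and thickened tori (\cite{G00}, \cite[\S4]{Honda}).
\begin{itemize}
\item[(T1)] $\tau(\inte W)$ is the integer part of $s(W)$.
\item[(T2)] If the dividing set of $\partial W$ consists of two longitudes, then every compact subset of $\inte W$ lies in a concentric tube $N\subset W$ with $\tau(N)=s(W)$.
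\item[(T3)] If $W\subset\inte W'$ are concentric convex solid tori and $n$ is a framing with $s(W)<n\leq s(W')$, then there is a tube $N$ with $W\subset N\subset W'$ and $\tau(N)=n$.
\end{itemize}
A tube $N'$ is exhausted by convex solid tori of slope $\tau(N')$, so (T3) also applies with $N'$ in place of $W'$.

\paragraph{Pseudogroups} We shall need to transport the elements of $G$ to other contact manifolds. By a \emph{pseudogroup} we mean a class $\cP$ of open topological embeddings between contact manifolds, with the following properties. It contains the coorientation preserving contact embeddings, it is stable under composition and inversion, and it contains every embedding which is locally in $\cP$.

Given $\cP$ and a contact manifold $Y$, let $\cG(Y)$ be the group generated by the homeomorphisms $j\phi j^{-1}$, extended by the identity, where $j:Z\to Y$ is in $\cP$ and $\phi\in\cont_0(Z)$. This group contains $\cont_0(Y)$ and its elements belong to $\cP$. If $j:Y\to Y'$ is in $\cP$, then $j\cG(Y)j^{-1}\subset\cG(Y')$. By cutting off contact Hamiltonians, every contact isotopy is a product of contact isotopies with arbitrarily small supports, so only these are needed to generate $\cG(Y)$. In particular, if $\tilde Y\to Y$ is a finite cover, every element of $\cG(Y)$ has a lift in $\cG(\tilde Y)$, obtained by lifting the isotopies.

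We say that $\cP$ is \emph{flexible} if some element of $\cG(J)$ sends $L_0$ into a tube $N\subset J$ with $\tau(N)<\tau(J)$. Otherwise $\cP$ is \emph{rigid}.

\section{Flexibility}\label{sec.flex}

Throughout this section $\cP$ is a flexible pseudogroup. We improve a single squeezing, step by step, into a smooth flow which is not contact.

\begin{lemm}\label{lemma.squeeze}
Let $N$ be a tube, $K\subset N$ a compact set and $V\subset N$ a concentric open solid torus. Then some element of $\cG(N)$ sends $K$ into $V$.
\end{lemm}

\begin{proof}
We may assume that $N=J$. Call a Legendrian core $L$ \emph{attracting} if every compact subset of $J$ can be sent into every neighbourhood of $L$ by an element of $\cG(J)$. This depends only on the Legendrian isotopy class of $L$, and $L_0$ is attracting by (A). By flexibility, some element of $\cG(J)$ sends a compact neighbourhood of $L_0$ into a tube with smaller $\tau$. By (A) again, an axis of this tube is attracting. Thus $S_+^aS_-^b(L_0)$ is attracting for some $a,b$ with $a+b>0$.

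Let $L$ be any attracting core, and identify $J$ with a tube around $L$. Transporting $\cG(J)$ to this tube, we see that $S_+^aS_-^b(L)$ is attracting. The automorphism $(x,y,z)\mapsto(-x,-y,z)$ of $J$ exchanges the two stabilizations of $L_0$, so $S_+^bS_-^a(L)$ is attracting as well. Hence $S_+^nS_-^n(L_0)$ is attracting for every multiple $n$ of $a+b$. Finally $V$ contains a Legendrian core, which can be stabilized inside $V$ until it is isotopic to one of these knots.
\end{proof}

Next we move a torus off itself. Let $E=\bbT^2\times\bbR$, with coordinates $(\theta,z,u)$ and contact form $dz+u\,d\theta$. For an open interval $I$ we set $E_I=\bbT^2\times I$, and we view $\cG(E_I)$ as a subgroup of $\cG(E)$.

\begin{lemm}\label{lemma.wall}
For all $a<b$ and $\varepsilon>0$, there exists $g\in\cG(E_{(a-\varepsilon,b+\varepsilon)})$ which sends $\{u\leq b\}$ into $\{u<a\}$ and moves the coordinates $(\theta,z)$ by less than $\varepsilon$.
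\end{lemm}

\begin{proof}
Consider $Y=\bbR^2\times\bbS^1$ with the form $dz+r^2d\theta$, and its core $C=\{r=0\}$. Setting $u=r^2$ identifies $Y\setminus C$ with $E_{(0,\infty)}$. The tori $\{u=1/2\}$ and $\{u=1\}$ are linearly foliated by Legendrian longitudes, so a small perturbation makes each of them convex with two longitudinal dividing curves. By (T2) there are concentric tubes $N_1,N_2$ with
$$
C\subset N_1\subset\{u<0.6\},\qquad \{u\leq0.9\}\subset N_2 .
$$
Lemma~\ref{lemma.squeeze} gives $h\in\cG(N_2)$ sending a neighbourhood $U$ of an axis of $N_2$ into $N_1$. Let $U'\subset U$ be given by (A). The solid torus $h(\inte U')$ is concentric in $N_1$, so the same lemma gives $h'\in\cG(N_1)$ sending $C$ into it. The element $k=h'^{-1}h$ of $\cG(N_2)$ satisfies
$$
C\subset k(U')\subset k(U)\subset N_1 .
$$
Choose $\phi\in\cont_0(N_2\setminus U')$ sending $k^{-1}(\{u\leq0.9\})$ into $U$. Then $g_0=k\phi k^{-1}$ belongs to $\cG(E_I)$ for some bounded interval $I$, and it sends $\{u\leq0.9\}$ into $\{u<0.6\}$.

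For integers $p,q>0$ and $l$, the map
$$
(\theta,z,u)\mapsto\Big(p\theta,\ qz+l\theta,\ \frac{qu-l}{p}\Big)
$$
is a finite contact covering of $E$ by itself. Lifting $g_0$ through it replaces $I$, $0.6$ and $0.9$ by their images under $u\mapsto(pu+l)/q$, which is an arbitrary increasing rational affine map. So for each $c\in[a,b]$ there are $c'<c<c''$ and an element of $\cG(E_{(c-\varepsilon,c+\varepsilon)})$ sending $\{u\leq c''\}$ into $\{u<c'\}$. By compactness, a finite product of these elements sends $\{u\leq b\}$ into $\{u<a\}$.

This product is the end of a compactly supported isotopy, so its lift to the universal cover moves points by a bounded amount. Its lift through the covering with $p=q$ and $l=0$ therefore moves $(\theta,z)$ by $O(1/p)$, and it keeps the other properties.
\end{proof}

\begin{prop}\label{prop.flex}
If $\cP$ is flexible, then the closure of $\cG(M)$ contains $\homeo_0(M)$.
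\end{prop}

\begin{proof}
Denote this closure by $\overline\cG$. Near a transverse knot, $M$ contains a copy of $E_I$ for some interval $I$. Let $\chi\leq0$ be a smooth function with compact support in $I$, equal to $-1$ on some interval. We claim that the flow of $\chi(u)\partial_u$ lies in $\overline\cG$.

At a positive time this flow is $\Psi(\theta,z,u)=(\theta,z,\psi(u))$, with $\psi(u)\leq u$. Take a fine subdivision $u_1<\dots<u_n$ of a segment of $I$ containing the support of $\chi$, and set $v_i=\psi(u_i)$. Let $g_i$ be given by Lemma~\ref{lemma.wall} with $a=v_i-\varepsilon$ and $b=u_i$. It sends the torus $\{u=u_i\}$ into $\{v_i-2\varepsilon<u<v_i-\varepsilon\}$. If $\varepsilon$ is small, this torus is fixed by $g_1,\dots,g_{i-1}$ and its image is fixed by $g_{i+1},\dots,g_n$. Hence $g_n\cdots g_1$ sends each slab $\{u_i\leq u\leq u_{i+1}\}$ into $\{v_i-2\varepsilon<u<v_{i+1}\}$. It is supported in $\{u_1-2\varepsilon<u<u_n+\varepsilon\}$ and moves $(\theta,z)$ by at most $n\varepsilon$. So it approximates $\Psi$, and the claim follows.

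What remains is a version of the classical smooth maximality theorem. Let $\mathfrak g$ be the set of smooth vector fields on $M$ whose flow lies in $\overline\cG$. By the product formulas for sums and brackets of flows, $\mathfrak g$ is a Lie algebra. It contains the contact vector fields, and it is invariant under the diffeomorphisms in $\overline\cG$. By the claim there is a Darboux chart, with form $dz-y\,dx$, in which some element of $\mathfrak g$ equals $\partial_y$. For a function $H$ with compact support in the chart, $\mathfrak g$ contains the contact field
$$
X_H=-H_y\,\partial_x+(H_x+yH_z)\,\partial_y+(H-yH_y)\,\partial_z ,
$$
and therefore also
$$
Y_H:=[\partial_y,X_H]-X_{H_y}=H_z\,\partial_y-H_y\,\partial_z=\mathrm{curl}(H\partial_x).
$$
Now $z\partial_y-y\partial_z=Y_{(y^2+z^2)/2}$ and $x\partial_y-y\partial_x=Y_{xz-y^3/6}+X_{y^2/2}$. Cutting off these functions, we see that on some round ball $B$ centred at the origin, every rotation agrees with a diffeomorphism in $\overline\cG$. Rotating the fields $Y_H$, we find in $\mathfrak g$ the curl of every field supported in $B$, that is, every divergence free field supported in $B$. Since $\mathrm{div}\,X_H=2H_z$, every field supported in $B$ has the same divergence as a sum of three rotated contact fields supported in $B$. So $\mathfrak g$ contains all the fields supported in $B$.

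As $\cont_0(M)$ is transitive, a partition of unity shows that $\mathfrak g$ contains all vector fields. Thus $\overline\cG$ contains $\diff_0(M)$, which is dense in $\homeo_0(M)$.
\end{proof}

\section{Rigidity}\label{sec.rigid}

Throughout this section $\cP$ is a rigid pseudogroup. This hypothesis concerns only the conjugates of contact isotopies, and we want to deduce that the conjugating maps themselves preserve $\tau$. The link is that $\tau(N)$ can be read from the action of $\cont_0(N)$: it is the smallest framing with which two parallel axes can link.

\begin{lemm}\label{lemma.key}
Let $j:N\to N'$ be an element of $\cP$ between two tubes, whose image contains an axis of $N'$. Then $j$ preserves the orientation, and $j_*\tau(N)\geq\tau(N')$.
\end{lemm}

\begin{proof}
Note that $j(N)$ is concentric in $N'$. We may assume that $N'=J$ and $L_0\subset j(N)$, and we number the framings of $J$ so that $\tau(J)=0$.

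Let $U\subset N$ be an open solid torus containing an axis of $N$. We claim that $\tau(j(U))\geq-1$. By (A), some $\phi\in\cont_0(N)$ sends $j^{-1}(L_0)$ into $U$. Then $j\phi j^{-1}\in\cG(J)$ sends $L_0$ into some concentric convex solid torus $W\subset j(U)$. If $s(W)<-1$, then by (T3) $W$ lies in a tube with $\tau=-1$, which contradicts rigidity. So $s(W)\geq-1$, and the claim follows from (T1).

Now identify $N$ with the space of $1$-jets on the circle. For an integer $k\geq0$, the $1$-jets of the functions $0$ and $\cos kx$ are two disjoint axes. They cobound a straight annulus, which induces the framing $\tau(N)\pm k$, and by~\eqref{eq.benn} the sign is $+$. Apply the claim to disjoint thin neighbourhoods of these axes. We get two Legendrian cores of $J$ with $\tb\geq-1$, which cobound an annulus inducing the framing $j_*(\tau(N)+k)$. Inequality~\eqref{eq.benn} gives
$$
j_*(\tau(N)+k)\geq-1\qquad\text{for every } k\geq0 .
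$$
Letting $k$ tend to infinity shows that $j$ preserves the orientation, and $k=0$ gives $j_*\tau(N)\geq-1$. The lift of $j$ to the double covers satisfies the same hypotheses. Hence $2j_*\tau(N)\geq-1$, and the integer $j_*\tau(N)$ is nonnegative.
\end{proof}

To apply this lemma we have to find tubes around the image of a Legendrian knot. We begin with unknots, for which the complement is again a solid torus. Here $\bbR^3=\bbS^3\setminus\{\infty\}$ carries the standard structure.

\begin{lemm}\label{lemma.unknot}
Let $f\in\cP$ be a homeomorphism of $\bbR^3$ and let $L$ be a standard unknot. Then every open solid torus $V\subset\bbR^3$ with core $f(L)$ has a core which is a standard unknot.
\end{lemm}

\begin{proof}
Assume the contrary. By (T1) there is a concentric convex solid torus $W\subset V$, containing $f(L)$ in its interior, with $s(W)<-1$.

Extend $f$ to $\bbS^3$ by fixing $\infty$. Let $L_1,L_2$ be two disjoint push-offs of $L$ in the Reeb direction. Any two of the standard unknots $L,L_1,L_2$ form a Hopf link. Split $\bbS^3$ along a convex torus into solid tori $W_1,W_2$ with cores $f(L_1),f(L_2)$. Their slopes are negative, by (T1) and the Bennequin inequality. Moreover $s(W_1)s(W_2)=1$, since the meridian of each is the Seifert longitude of the other. So we may assume that $s(W_2)\geq-1$.

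Both $W$ and $W_2$ are concentric in the open solid torus $V_1=\bbS^3\setminus f(L_1)$. Choose a convex solid torus $W'\subset V_1$ containing both in its interior. By (T1) we have $s(W')\geq-1$, so (T3) gives a tube $N_1$ with $W\subset N_1\subset W'$ and $\tau(N_1)=-1$. A contact isotopy of the connected set $V_1\setminus W$ brings a point of $V_1\setminus W'$ to $\infty$; replacing $N_1$ by its image, we may assume that $\infty\notin N_1$. Then
$$
f^{-1}:N_1\to N':=\bbS^3\setminus L_1
$$
is an element of $\cP$ between tubes which preserves the Seifert framing. Furthermore $\tau(N')=-1$, and $f^{-1}(W)$ contains the axis $L$ of $N'$.

Choose $k$ with $k\,s(W)<-k-1$. Pass to the $k$-fold covers, and number the framings from the lift of the Seifert framing. Then $\tau(\tilde N_1)=\tau(\tilde N')=-k$ and $s(\tilde W)=k\,s(W)$. By (T3) there is a tube $N$ with $\tilde W\subset N\subset\tilde N_1$ and $\tau(N)=-k-1$. Lemma~\ref{lemma.key}, applied to the restriction to $N$ of the lift of $f^{-1}$, gives $-k-1\geq-k$. This is a contradiction.
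\end{proof}

\begin{prop}\label{prop.rigid}
If $\cP$ is rigid, then every homeomorphism in $\cP$ preserves $\tau$ locally.
\end{prop}

\begin{proof}
Let $f\in\cP$. Every point lies in an open ball $B$ such that $B$ and $f(B)$ are tight. Every tight structure on $\bbR^3$ is isomorphic to the standard one (\cite{E93}), so we may assume that $f$ is a homeomorphism of the standard $\bbR^3$.

Let $L$ be a Legendrian core of an open solid torus $V$, and let $N'\subset V$ be a tube with axis $L$. Choose a compact smooth solid torus $W_0\subset N'$ with core $L$, having a meridian $m\subset\partial W_0$ which is a standard unknot. Let $O$ be a tube around $m$, relatively compact in $N'\setminus L$. By Lemma~\ref{lemma.unknot}, $f(O)$ has a core $m'$ which is a standard unknot. If $g$ is a diffeomorphism close enough to $f$, then $g^{-1}(m')$ is a core of $O$. After composing $g$ with an isotopy supported in $O$, we get $g(m)=m'$.

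The solid torus $W=g(W_0)$ lies in $f(N')$, contains $f(L)$ in its interior, and has $m'$ as a meridian. By (C1) we may assume that $\partial W$ is convex and that its dividing set meets $m'$ in two points. The dividing set consists of an even number of parallel essential curves, which are not meridians; hence it consists of two longitudes. By (T2) there is a tube $N$ with $f(L)\subset N\subset f(N')$.

Apply Lemma~\ref{lemma.key} to $f^{-1}:N\to N'$. It shows that $f$ preserves the orientation and that $\tau(N)\geq\tb(L)$. Therefore $\tau(f(V))\geq\tau(V)$. The same argument for $f^{-1}$ gives the equality.
\end{proof}

\section{Approximation}\label{sec.approx}

\begin{prop}\label{prop.approx}
A homeomorphism $f:(M,\xi)\to(M',\xi')$ between closed contact manifolds which preserves $\tau$ locally is a uniform limit of contactomorphisms.
\end{prop}

Fix a Riemannian metric on $M$ and $\delta>0$. A subset of $M$ is \emph{small} if its diameter is at most a universal constant times $\delta$. We take $\delta$ so small that $f$ preserves $\tau$ on all small solid tori, and that small sets and their images under $f$ lie in Darboux balls.

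We shall start with a diffeomorphism $g$ very close to $f$, and set $\eta=g^*\xi'$. A \emph{correction} consists in composing $g$ on the right with the end of an isotopy supported in a union of disjoint small open sets. After a bounded number of corrections, $f^{-1}g$ is still $O(\delta)$-close to the identity, and $\eta$ is tight on small sets. Thus it is enough to reach the equality of plane fields $\eta=\xi$ after a bounded number of corrections.

We call a handlebody $H\subset M$ \emph{good} if it is cut into small embedded balls by disjoint properly embedded discs whose boundaries are standard unknots. The hypothesis on $f$ is used only in the following lemma.

\begin{lemm}\label{lemma.handlebody}
Let $K$ be a compact subset of the interior of a good handlebody $H$. If $g$ is close enough to $f$, then a bounded number of corrections make $\eta=\xi$ near $K$.
\end{lemm}

\begin{proof}
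\emph{Step 1: a normal form for $H$.} Make the discs, and the planar surfaces into which they cut $\partial H$, collared and convex. By (C3), the dividing set on the rounded boundary of each ball is a single circle, which crosses each disc of that ball along one arc. We now cut $H$ further, along discs bounded by curves which meet the dividing set twice. First we use curves surrounding consecutive discs, until each ball has at most three discs. Then we replace each disc by fourteen parallel copies.

The thirteen slabs between these copies are called alternately \emph{bars} and \emph{nodes}, beginning and ending with a bar, and all the other balls are also called nodes. On each node with fewer than three discs we mark the missing number of small discs in $\partial H$, centred on the dividing set, and we call these discs \emph{free}. By (C2) and (C1), we may assume that all the discs are bounded by standard unknots, and that all the discs and all the pieces of $\partial H$ are collared and convex. This moves $\partial H$ only within a thin neighbourhood of itself, so $K$ remains in the interior.

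The nodes are pairwise disjoint, and each is bounded by three discs and a pair of pants. Each bar is bounded by two discs and an annulus. Nodes and bars form a graph in which every cycle has at least seven nodes, and at least one of the two nodes at the ends of each bar has a free disc.

Let $b$ be a bar, joining the nodes $B$ and $B'$. Leaving $B$ through its two other discs, we reach two free discs $D_1,D_2$ after visiting at most two further nodes in total (a disc of $B$ which is free is itself taken as $D_i$). Likewise we reach two free discs $D_1',D_2'$ from $B'$. At most six nodes are involved, so they are distinct. Join $D_1$ to $D_1'$ and $D_2$ to $D_2'$ by two disjoint \emph{auxiliary bars}. These are small balls running outside $H$ along $\partial H$, whose lateral annuli are collared and convex. We obtain a graph in the shape of the letter $\Theta$, with central edge $b$. The nodes and bars along each of its three cycles form a small solid torus with corners, which we call a \emph{test torus}. We do this for every bar $b$ of $H$; auxiliary bars attached to different $b$ are allowed to intersect.

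\medskip
\emph{Step 2: the choice of $g$.} By (C3), the dividing set of each annulus consists of two arcs joining the two boundary circles. That of each pair of pants consists of three arcs, one between each pair of boundary circles. Hence the dividing set on the rounded boundary of a test torus $W$ meets a meridian twice, and consists of two longitudes. Let $s_\xi(W)$ be the corresponding framing. There is a contact vector field transverse to all the faces of $W$ and pointing outwards; near the corners it is a translation of the $(x,y)$-plane. Its flow pushes a slightly rounded copy of $W$ over $W$ in positive time, and into $\inte W$ in negative time. By (T1) we get small open solid tori $V^\pm$, concentric with $W$, such that
$$
\overline{V^-}\subset\inte W,\qquad W\subset V^+,\qquad \tau(V^-)=\tau(V^+)=s_\xi(W).
$$

Around the boundaries $m$ of all the discs, choose disjoint thin tubes $O_m$. We require that for each test torus $W$, the closure of $O_m$ either is disjoint from $W$ or lies in $V^+\setminus\overline{V^-}$. By hypothesis $f(O_m)$ has a Legendrian core $m'$ with contact framing $f_*\tb(m)$. All these choices are independent of $g$. If $g$ is close enough to $f$, then $g^{-1}(m')$ is a core of $O_m$, which is Legendrian for $\eta$ with contact framing $\tb(m)$. By the Legendrian neighbourhood theorem, a correction supported in the tubes $O_m$ makes $\eta=\xi$ near every $m$. If $g$ was close enough to $f$, then after this correction every test torus satisfies
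\begin{equation}\label{eq.sandwich}
f(\overline{V^-})\subset g(\inte W),\qquad g(W)\subset f(V^+),
\end{equation}
and $g_*=f_*$ on its framings.

\medskip
\emph{Step 3: the twists.} By (C1), a $C^\infty$-small perturbation makes all the discs, annuli and pairs of pants convex for $\eta$, while they remain convex for $\xi$. Since $\eta$ is tight on small sets, its dividing sets have the shape described in step~2, and they have the same endpoints as those of $\xi$. On a disc the two dividing sets are therefore isotopic relative to the boundary. On an annulus they differ by some number of half Dehn twists. On a pair of pants they differ by some number of half twists along each of the three boundary circles. We count the twists using the boundary orientation of the balls. For any bar $b$, auxiliary or not, let $t(b)\in\frac12\bbZ$ be the sum of the twist of its annulus and of the twists of the two adjacent pairs of pants along the boundary circles of this annulus.

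Let $W$ be a test torus. Round its corners in the region where $\eta=\xi$, keeping~\eqref{eq.sandwich}. The boundary is convex for both structures. The twist along a circle which is capped off by a disc of $\partial W$ does not affect the isotopy class of the dividing set. All the other twists are along meridians of $W$. Hence the dividing set of $\eta$ consists of two longitudes, whose framing $s_\eta(W)$ satisfies
$$
s_\eta(W)-s_\xi(W)=\pm\sum_{b\subset W}t(b).
$$
On the other hand $\tau(f(V^-))=\tau(f(V^+))=f_*s_\xi(W)$, by the hypothesis on $f$. So~\eqref{eq.sandwich} and (T1) give $g_*s_\eta(W)=f_*s_\xi(W)$, and the above sum vanishes.

For a bar $b$ of $H$, consider the three test tori of its graph $\Theta$. Add the sums for the two which contain $b$, and subtract the sum for the third. The result is $2t(b)$. Thus $t(b)=0$ for every bar of $H$.

\medskip
\emph{Step 4: conclusion.} Near a circle $m$, the half turn $(\theta,x,y)\mapsto(\theta+\pi,x,y)$ preserves the plane field $\xi$. Cut it off to $(\theta+\pi\rho(x^2+y^2),x,y)$, where $\rho$ equals $1$ near $0$ and has very small support. This correction preserves all the collared surfaces and keeps $\eta=\xi$ near $m$. It adds a half twist on the unique pair of pants bounded by $m$, and the opposite half twist on the adjacent annulus of $\partial H$, if there is one. Using powers of these maps, we cancel all the twists on the pairs of pants. Since the numbers $t(b)$ are unchanged, the twists on the annuli of $\partial H$ vanish too.

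Now by (C2) one correction makes $\eta=\xi$ near all the discs and near $\partial H$. By (C3) another one, supported in the interiors of the nodes and bars, makes $\eta=\xi$ on $H$.
\end{proof}

It remains to choose $K$ so large that the rest of the contact structure is forced by tightness. The construction is a variant of Giroux's contact cell decompositions (\cite{G02}).

\begin{lemm}\label{lemma.cells}
There is a compact set $K$, contained in the interior of a good handlebody, with the following property: if $\eta=\xi$ near $K$ and $\eta$ is tight on small sets, then two corrections make $\eta=\xi$ on $M$.
\end{lemm}

\begin{proof}
Take the handle decomposition associated with a smooth triangulation of mesh $\delta$, and let $H_1$ be the union of the handles of index $0$ and $1$. The meridians of the $1$-handles are unknots in disjoint small balls. After an isotopy supported in these balls they are standard unknots, so that $H_1$ is good. Remove a thin collar from $H_1$ to get $H_0\subset\inte H_1$. The manifold $M\setminus\inte H_0$ is cut into small balls by disjoint small properly embedded discs $F$.

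After a $C^0$-small isotopy of $H_0$ and of these discs, each $\partial F$ is Legendrian, and the characteristic foliation of $F$ has only nondegenerate singular points. We may also make the sources and sinks \emph{radial}, meaning that near each of them $F$ lies in the plane $z=0$ of a chart with contact form $dz+r^2d\theta$. Indeed, take such a chart, with $\partial F$ along the $x$-axis in the case of a boundary point. Then $F$ is the graph of a function $v$ with $1+\det\mathrm{Hess}\,v(0)>0$. This inequality persists for $tv$, $0\leq t\leq 1$, so we can cut off $v$ near the origin by a slowly varying function of $\log r$ without creating singular points. Finally, a generic perturbation removes the saddle connections in the interior of $F$.

By tightness $F$ has no closed leaf. It has no oriented cycle of saddle connections either, since at a saddle on $\partial F$ the two boundary separatrices are both stable or both unstable. Let $\Lambda$ be the union, over all the discs $F$, of the boundaries, the singular points and the separatrices. By the Poincar\'e--Bendixson theorem $\Lambda$ is a finite graph with Legendrian edges. Moreover $F\setminus\Lambda$ is the union of finitely many families of leaves going from a source to a sink, each family being parametrized by an open interval.

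We set $K=H_0\cup\Lambda$. After a small contact isotopy of $H_1$ and a perturbation of its boundary, $\Lambda$ avoids the Legendrian meridians of $H_1$, and meets $\partial H_1$ transversally and away from its vertices. Add to $H_1$ a thin regular neighbourhood of the graph $\Lambda\setminus\inte H_1$, chosen so that two of its meridians around each edge are standard unknots. The result is a good handlebody which contains $K$ in its interior.

Now suppose that $\eta=\xi$ on an open neighbourhood $U$ of $K$. In each family of leaves choose a compact subinterval, so large that the chosen leaves cover a neighbourhood of $F\setminus U$ in $F$. Together with their endpoints, these leaves form bigons whose boundaries lie in $U$, and which meet each other and $\partial F$ only at their tips.

We round the tips inside $U$, as follows. Near a tip, the bigon is a sector of the plane $z=0$. Replace its corner by a smooth embedded arc which avoids the origin, lies in a slightly wider sector, and satisfies $\int r^2d\theta=0$. Such an arc is obtained by crossing the sector very near the origin and compensating by a slight backward turn further out. Its Legendrian lift joins the two sides of the bigon. After shrinking the picture by $(r,\theta,z)\mapsto(cr,\theta,c^2z)$, a $C^1$-small perturbation of $F$ in the wider sector makes $F$ contain this lift.

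In this way we obtain disjoint smooth discs $D$ in the interior of $F$, with Legendrian boundary, such that $F\setminus\bigcup\inte D\subset U$. Along each of the two leaves in $\partial D$ the contact plane makes half a turn relative to $F$. So $|\tb(\partial D)|\leq1$, and $\partial D$ is a standard unknot by the Bennequin inequality. By (C1), after a further perturbation of $F$, each $D$ is collared and convex for both $\xi$ and $\eta$. By (C3) both dividing sets are single arcs. So by (C2) a correction, supported away from $H_0$ and from the rest of the discs $F$, makes $\eta=\xi$ near every $D$.

The two structures now agree on a regular neighbourhood of $H_0\cup\bigcup F$, whose complement is a union of disjoint small balls. By (C3), one more correction gives $\eta=\xi$.
\end{proof}

Proposition~\ref{prop.approx} follows by applying Lemma~\ref{lemma.handlebody} to the set $K$ of Lemma~\ref{lemma.cells}, and letting $\delta$ tend to zero.

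\section{Proof of the theorem}

Let $G$ be a closed subgroup of $\homeo(M)$ containing $\cont_0(M)$. Let $\cP$ be the class of embeddings between contact manifolds which are locally of the form $c'^{-1}gc$, where $g\in G$ and $c,c'$ are coorientation preserving contact embeddings of open sets into $M$. By the contact disc theorem (\cite[\S2.6]{Geiges}), every germ of a coorientation preserving contactomorphism of $M$ is the germ of an element of $\cont_0(M)$. It follows that $\cP$ is a pseudogroup, and it obviously contains $G$.

It also follows that an element of $\cP$ with values in $M$ is locally of the form $gc$. So the group $\cG(M)$ is generated by elements $g(c\phi c^{-1})g^{-1}$, where $\phi$ is the end of a contact isotopy supported in the domain of $c$. Hence $\cG(M)\subset G$.

If $\cP$ is flexible, then $G$ contains $\homeo_0(M)$ by Proposition~\ref{prop.flex}. If $\cP$ is rigid, then every element of $G$ preserves $\tau$ locally by Proposition~\ref{prop.rigid}, and so it is a contact homeomorphism by Proposition~\ref{prop.approx}. We have already seen that the closed subgroup $\homeo_0(M,\xi)$ is proper; therefore it is maximal. \qed

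\paragraph{Proof of Corollary~\ref{coro.knot}} The stabilizer $G$ of $\cV$ contains $\cont_0(M)$. Let us check that it is closed. Suppose that $f_k\in G$ converges to $f$, and let $V\in\cV$. Choose a relatively compact concentric $V'\subset V$ which is in $\cV$. For large $k$ the solid torus $f_k(V')$ is concentric in $f(V)$, and so $f(V)\in\cV$. The same holds for $f^{-1}$.

A tube around a stabilization of $L$ is not in $\cV$, since all its Legendrian cores have smaller Thurston--Bennequin number than $L$. But a smooth isotopy carries this tube to a solid torus with core $L$. So $G$ does not contain $\homeo_0(M)$, and the theorem applies. \qed

\paragraph{Proof of Corollary~\ref{coro.conj}} Let $\cP$ be the class of embeddings $j$ such that every point of the domain has a neighbourhood $O$ with the following property: a homeomorphism $h$ with compact support in $O$ preserves $\tau$ locally if and only if $jhj^{-1}$ does. This is a pseudogroup. By Proposition~\ref{prop.approx} and Alexander's trick, a homeomorphism of $M$ supported in a ball belongs to $\homeo_0(M,\xi)$ if and only if it preserves $\tau$ locally, and the same holds in $M'$. So the conjugating homeomorphism belongs to $\cP$.

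The same criterion shows that the generators of $\cG(M)$ with small support lie in the proper closed subgroup $\homeo_0(M,\xi)$. By Proposition~\ref{prop.flex}, $\cP$ is rigid, and the first assertion follows from Propositions~\ref{prop.rigid} and~\ref{prop.approx}.

Finally, on a closed oriented $3$-manifold every homotopy class of cooriented plane fields contains a positive contact structure, by the theorem of Lutz and Martinet (see \cite{Geiges}). Among the classes with zero Euler class, Gompf's invariant $\theta$, which is preserved by orientation preserving diffeomorphisms, takes infinitely many values (\cite[\S4]{Gompf}). This gives infinitely many pairwise non-isomorphic contact structures. The corresponding groups $\homeo_0(M,\xi)$ are transitive, maximal and pairwise non-conjugate. \qed

\end{document}
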